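# Local embedding of strictly pseudoconvex CR manifolds in dimension five, with optimal regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth strictly pseudoconvex CR manifold of dimension five is locally CR embeddable in $\mathbb C^3$. This settles the remaining case of the local embedding problem of Kohn and Kuranishi. More precisely, in every dimension $2n-1\ge5$, a structure of Hölder–Zygmund class $\Lambda^s$, $3/2<s\le\infty$, has local embeddings of class $\Lambda^{s+1/2}$, and the gain $1/2$ is optimal. We also solve the integrability problem for CR vector bundles in dimension five.

## 1. Introduction

Let $\Lambda^s$ be the Hölder–Zygmund class. Thus $\Lambda^s=C^s$ for non-integer $s>0$, $C^m\subset\Lambda^m$ for integers $m\geq 1$, and $\Lambda^\infty=C^\infty$ locally.

A *CR structure of class $\Lambda^s$* on a smooth manifold $M^{2n-1}$ is a subbundle $\mathcal V\subset\mathbb CTM$ of rank $n-1$, locally spanned by vector fields with $\Lambda^s$ coefficients, such that $\mathcal V\cap\overline{\mathcal V}=0$ and $[\mathcal V,\mathcal V]\subset\mathcal V$. It is *strictly pseudoconvex* if its Levi form is definite. A *CR embedding* is an embedding into $\mathbb C^n$ whose components are annihilated by $\mathcal V$.

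### Previous results

Smooth strictly pseudoconvex structures are locally embeddable in dimension at least 9 (Kuranishi [K]) and in dimension 7 (Akahori [A]). Webster [W1] and Catlin [C] gave other proofs. The statement is false in dimension 3 (Nirenberg [N]).

In dimension 5 it holds for compact $M$ (Boutet de Monvel [B]), but the local problem has remained open. Nagel and Rosay [NR] showed that the local homotopy formula used in higher dimensions does not exist there. The analogous problem for CR vector bundles was likewise solved only in dimension at least 7 [W2, GW2].

For finite smoothness, the best result I know is that of Gong and Webster [GW1], improving on Ma and Michel [MM]. In dimension at least 7, a $C^m$ structure with integer $m\ge4$ has an embedding of class $C^a$ for all $a<m+1/2$. For real $m>3$ they obtain all $a<m$. They conjectured that $m\ge2$ suffices and suggested that $a=m+1/2$ is attainable. For the related Newlander–Nirenberg problem with boundary, Shi [S] obtained a gain of almost $1/2$ for $m>3/2$.

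### New results

**Theorem A.** *Let $n\ge3$ and $3/2<s\le\infty$. Every strictly pseudoconvex CR structure of class $\Lambda^s$ on $M^{2n-1}$ has, near each point, a CR embedding into $\mathbb C^n$ of class $\Lambda^{s+1/2}$.*

The case $n=3$, $s=\infty$ solves the five-dimensional problem. The cases $s=2,3,\dots$ answer both regularity questions of [GW1].

**Theorem B.** *Under the same hypotheses, let $\Theta$ be a square matrix of $(0,1)$-forms of class $\Lambda^s$ with $(\bar\partial_b+\Theta)^2=0$. Near each point there is an invertible matrix $A$ of class $\Lambda^{s+1/2}$ with $\bar\partial_bA+\Theta A=0$. Thus CR vector bundles are locally trivial in dimension five as well.*

**Theorem C.** *For $n\ge3$ and $3/2<s<\infty$ there is a strictly pseudoconvex CR structure of class $\Lambda^s$ near $0\in\mathbb R^{2n-1}$ that has no CR embedding near $0$ of class $\Lambda^c$ for any $c>s+1/2$. If $s$ is an integer, the structure can be taken of class $C^s$.*

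### The idea

As in [K, W1, GW1], we repeatedly correct an approximate embedding $Z=(Z^1,\dots,Z^n)$ with error $\omega=\bar\partial_bZ$. We keep the image of $Z$ inside a *compact* convex hypersurface, on which Henkin's global homotopy formula holds even in dimension five.

Put $h=\operatorname{Re}Z^n$ and work on the cap $\{h<\rho\}$. We apply the global formula to a cutoff of $e^{-\mu Z^n}\omega$. The cutoff leaves an error that is linear in $\omega$, as [NR] leads one to expect. But this error carries the factor $e^{\mu(h-\rho)}$, which is small on a smaller cap.

If we know only that $|\omega|\le\varepsilon$, we must take $\mu\lesssim\log(1/\varepsilon)$. Shrinking $\rho$ by $\sigma$ then gives error $\varepsilon^{1+c\sigma}$, which is not enough because the shrinkages must be summable.

The new point is to *keep the exponential profile in the induction*. A bound $|\omega|\le\varepsilon e^{\lambda(h-\rho)}$ restricts only the increment $\mu-\lambda$. The weights therefore accumulate and become much larger than $\log(1/\varepsilon)$. At step $j$ we use weight $j^2$, shrink by about $j^{-3/2}$, and have error at most $\exp(-j^{5/4})$.

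Nash–Moser smoothing does not respect this profile. Instead we smooth the error within its cohomology class, by a linear and almost local operation. This also gives the endpoint regularity.

The proof uses only Henkin's formula and standard facts about $\Lambda^s$. Holomorphic damping factors go back to Carleman, osculation by model structures to Folland and Stein [FS], and paraproducts to Bony (see [BCD]). The use of dilations and of the Friedrichs commutator follows [GW1].

## 2. Function spaces

Put $d=2n-1$. Let $B_R\subset\mathbb R^d$ be the open ball of radius $R$ about $0$, and let $G^r$ be the open $r$-neighbourhood of a set $G$.

Fix a smooth function equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $S_k$ be the Fourier multiplier obtained by evaluating it at $2^{-k}\xi$. Put $\Delta_0=S_0$, $\Delta_k=S_k-S_{k-1}$, and
$$\|f\|_0=\sup|f|,\qquad \|f\|_a=\sup_{k\ge0}2^{ka}\|\Delta_kf\|_0\quad(a>0).$$
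The latter is the norm of $\Lambda^a$. For open $G$, $\|f\|_{a,G}$ is the infimum of the norms of the extensions of $f|_G$.

We use the following standard facts [BCD, T]. The space $\Lambda^a$ is an algebra and is stable under composition with smooth functions. On a ball, its norm is equivalent to the sup norm plus the supremum of $|v|^{-a}$ times the $m$-th difference with step $v$, for any integer $m>a$. Finally, for $a>0$,
$$\operatorname{supp}\hat f_k\subset\{|\xi|\le C2^k\},\quad \|f_k\|_0\le2^{-ka}\quad\Longrightarrow\quad\Big\|\sum_k f_k\Big\|_a\le C'.\tag{2.1}$$

Let $\phi$ be a Schwartz function, $\phi_\tau=\tau^{-d}\phi(\cdot/\tau)$, and let $V=v\cdot\nabla$ have Lipschitz coefficients. Integration by parts gives Friedrichs' identity
$$[V,\phi_\tau*]f(x)=\int k(x,y)\,(f(y)-f(x))\,dy,\qquad \int|k(x,y)|\,dy\le C\|\nabla v\|_0,\tag{2.2}$$
where $k(x,y)=(v(x)-v(y))\cdot\nabla\phi_\tau(x-y)+\phi_\tau(x-y)\operatorname{div}v(y)$.

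**Lemma 1.** *If $b>1$, $0\le a\le b$ and $k\ge4$, then $\|[V,\Delta_k]f\|_0\le C2^{-ka}\|v\|_b\|f\|_a$.*

*Proof.* Put $g=S_{k-4}f$. Since $\|f-g\|_0\le C2^{-ka}\|f\|_a$, (2.2) handles $f-g$. By Fourier supports,
$$[V,\Delta_k]g=-\Delta_k\big((v-S_{k-4}v)\cdot\nabla g\big).$$
Now use $\|v-S_{k-4}v\|_0\le C2^{-kb}\|v\|_b$ and $\|\nabla g\|_0\le C\sum_{l\le k}2^{l(1-a)}\|f\|_a\le C2^{k(b-a)}\|f\|_a$. ∎

## 3. Normalization

Put $s_0=s$ if $s<\infty$, and $s_0=2$ if $s=\infty$. From now on $b$ denotes a **finite** exponent with $s_0\le b\le s$. Greek indices run from $1$ to $n-1$.

Choose coordinates $x=(z,t)\in\mathbb C^{n-1}\times\mathbb R$ centred at the given point, with $\mathcal V_0$ spanned by the $\partial_{\bar z_\alpha}$. Near $0$, $\mathcal V$ has a frame
$$X_\alpha=\partial_{\bar z_\alpha}+\sum_\beta g_{\alpha\beta}\partial_{z_\beta}+g_\alpha\partial_t,$$
where $g_{\alpha\beta},g_\alpha\in\Lambda^s$ vanish at $0$. The bracket $[X_\alpha,X_\beta]$ lies in $\mathcal V$ and annihilates every $\bar z_\gamma$, so it is zero.

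Non-isotropic dilation replaces the coefficients by $g_{\alpha\beta}(\delta z,\delta^2t)$ and $\delta^{-1}g_\alpha(\delta z,\delta^2t)$. As $\delta\to0$, the dilated fields converge uniformly on $B_5$ to fields
$$L_\alpha=\partial_{\bar z_\alpha}+\sum_\beta(p_{\alpha\beta}z_\beta+q_{\alpha\beta}\bar z_\beta)\partial_t.$$
They also converge in $\Lambda^{s_0}(B_5)$, because differences of order $m>s_0$ and step $v$ of the dilated coefficients are $O(\delta^{s_0-1}|v|^{s_0})$. Hence the $L_\alpha$ commute, that is, $q_{\alpha\beta}=q_{\beta\alpha}$. They annihilate $z$ and
$$w=t-\sum p_{\alpha\beta}\bar z_\alpha z_\beta-\operatorname{Re}\sum q_{\alpha\beta}\bar z_\alpha\bar z_\beta.$$
The Hermitian form $\operatorname{Im}w$ has matrix $\frac i2(p_{\alpha\beta}-\bar p_{\beta\alpha})$. Up to a factor this is the Levi matrix at $0$, so it is definite.

Thus, after a linear change in the target, $(z,w)$ maps $\mathbb R^d$ diffeomorphically onto $\{\operatorname{Im}w=|z|^2\}$. Composing with $(z,w)\mapsto(2z,-2iw)/(1-iw)$ gives a smooth diffeomorphism
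$$Z_*:\mathbb R^d\to\mathbb S\setminus\{2e_n\},\qquad \mathbb S=\{\zeta\in\mathbb C^n:|\zeta-e_n|=1\},$$
where $e_n=(0,\dots,0,1)$. It satisfies $L_\alpha Z_*=0$, $Z_*(0)=0$ and $\operatorname{Re}Z_*^n=|Z_*|^2/2$.

From now on $X_\alpha$ denotes the dilated field multiplied by a fixed cutoff that is supported in $B_5$ and equals $1$ on $B_4$. A *form* is a tuple $\eta=(\eta_\alpha)$, possibly vector valued. We write
$$\bar\partial_Xu=(X_\alpha u),\qquad \bar\partial_X\eta=(X_\alpha\eta_\beta-X_\beta\eta_\alpha),$$
and similarly for other tuples of vector fields. On $B_4$ we have $X_\alpha\bar z_\beta=\delta_{\alpha\beta}$, and $\bar\partial_X^2u=0$ for $u\in C^2$. Moreover
$$\|X\|_{s_0}\le C,\qquad \|\bar\partial_XZ_*\|_{s_0}\to0\quad\text{as }\delta\to0.\tag{3.1}$$

**Constants.** The constants $C,N$ may change from line to line. They depend only on the model $(L,Z_*)$, on the exponents involved, and on an upper bound for $\|X\|_b$. In particular, for $b=s_0$ they are independent of small $\delta$.

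**Approximate embeddings.** Let $\mathcal Z$ be the set of $C^2$ maps $Z:\mathbb R^d\to\mathbb C^n$ with
$$\operatorname{supp}(Z-Z_*)\subset B_4,\qquad\|Z-Z_*\|_{C^2}\le\kappa.$$
Fix $0<\rho_*\le1/3$ with $\operatorname{Re}Z_*^n>3\rho_*$ outside $B_{1/2}$. Then fix $\kappa\le\rho_*/2$ so small that the following hold for all $Z\in\mathcal Z$.

1. The map $Z$ is an embedding, and $\Sigma_Z=Z(\mathbb R^d)\cup\{2e_n\}$ is a radial graph over $\mathbb S$. It has a uniformly convex defining function $\varrho$ that differs from $|\zeta-e_n|^2-1$ by $O(\kappa)$ in $C^2$. This difference is smooth if $Z$ is smooth, and is bounded in $C^3$ if $Z-Z_*$ is.

2. The forms $dZ^1,\dots,dZ^n,d\bar z_1,\dots,d\bar z_{n-1}$ are a coframe. The dual frame $T_1,\dots,T_n,Y_1,\dots,Y_{n-1}$ is uniformly bounded in $C^1(B_4)$.

The $Y_\alpha$ commute and span the CR structure induced by $Z$. Evaluating the coframe on $X_\alpha$ gives
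$$X_\alpha-Y_\alpha=\sum_m(X_\alpha Z^m)\,T_m\quad\text{on }B_4.\tag{3.2}$$
The height function $h=\operatorname{Re}Z^n$ satisfies
$$h\ge-\rho_*,\qquad\{h\le2\rho_*\}\subset B_{1/2},\qquad|\nabla h|\le C_0\ \text{ on }B_4,\tag{3.3}$$
with a fixed $C_0\ge1$. The set $\{h<\rho_*\}$ contains the fixed neighbourhood $U=\{\operatorname{Re}Z_*^n<\rho_*/2\}$ of $0$.

## 4. Henkin's operators

We use the following classical theorem ([H]; see also [CS, Chapter 11]).

**Henkin's formula.** *Let $\Sigma=\{\varrho=0\}\subset\mathbb C^n$, $n\ge3$, be a smooth compact hypersurface, where $\varrho$ has positive definite real Hessian. Put $\varrho_j=\partial\varrho/\partial\zeta_j$ and*
$$\gamma=\sum\varrho_j(\zeta)\,d\zeta_j,\qquad\gamma'=\sum\varrho_j(\zeta')\,d\zeta_j,$$
$$\Phi=\sum\varrho_j(\zeta)(\zeta_j-\zeta_j'),\qquad\Psi=\sum\varrho_j(\zeta')(\zeta_j-\zeta_j').$$
*For a $(0,q)$-form $g$ on $\Sigma$, $q=1,2$, let $\mathcal H_qg(\zeta')$ be the tangential part of*
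$$c_{n,q}\int_{\zeta\in\Sigma}g(\zeta)\wedge\frac{\gamma\wedge\gamma'\wedge(\bar\partial_\zeta\gamma)^{n-1-q}\wedge(\bar\partial_{\zeta'}\gamma')^{q-1}}{\Phi^{n-q}\,\Psi^{q}},$$
*with suitable numerical constants $c_{n,q}$. Then every smooth $(0,1)$-form $f$ on $\Sigma$ satisfies*
$$f=\bar\partial_b\mathcal H_1f+\mathcal H_2\bar\partial_bf$$
*in the sense of distributions.*

This is the only place where $n\ge3$ is used.

Let $Z\in\mathcal Z$ be smooth. Using $Z$ and the frame $Y_\alpha$, transport $\mathcal H_1,\mathcal H_2$ from $\Sigma_Z$ to operators $P,Q$. We apply them to data supported in $B_3$ and evaluate the results on $B_3$.

**Lemma 2.** *Uniformly for smooth $Z\in\mathcal Z$, the following hold.*

*(a) For forms $f\in C^1_c(B_3)$ we have $f=\bar\partial_YPf+Q\bar\partial_Yf$ on $B_3$. Also*
$$\|Pf\|_{C^{1/2}(B_3)}\le C\|f\|_0,\qquad\sup_{B_3}|Qg|\le C\|g\|_0.$$

*(b) Suppose also that $\|Z-Z_*\|_{C^3}\le1$. Let $\mathcal K$ be a scalar entry of $P$ or $Q$, let $\varphi\in C_c^1(B_3)$, and let $g$ be bounded with Fourier support in $\{R/4\le|\xi|\le4R\}$, $R\ge1$. Then*
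$$\sup_{B_3}|\mathcal K(\varphi g)|\le CR^{-1/2}\big(\|\varphi\|_0+R^{-1/2}\|\nabla\varphi\|_0\big)\|g\|_0.$$

*Proof.* Put $\zeta'=Z(x)$ and $\zeta=Z(y)$, with $x,y\in B_3$. Convexity gives $\operatorname{Re}\Phi\ge c|\zeta-\zeta'|^2$ and $-\operatorname{Re}\Psi\ge c|\zeta-\zeta'|^2$. Also $|\Phi-\Psi|\le C|\zeta-\zeta'|^2$. Hence
$$|\Phi|\asymp|\Psi|\ge c|x-y|^2.$$
For fixed $\zeta'$, the function $\operatorname{Im}\Psi$ is affine in $\zeta$. Its gradient is tangent to $\Sigma_Z$ at $\zeta'$ and has size comparable to $1$. Projecting to that tangent space, we obtain
$$\operatorname{vol}\{y\in B_3:|\Psi|\le\tau\}\le C\tau\cdot\tau^{(d-1)/2}=C\tau^n.\tag{4.1}$$

Each scalar kernel has the form $K(x,y)=\mathcal N(x,y)\Phi^{q-n}\Psi^{-q}$. Here $|\mathcal N|\le C|x-y|$, because $\gamma\wedge\gamma'=\gamma\wedge(\gamma'-\gamma)$. So $|K|\le C|\Psi|^{1/2-n}$, and (4.1) gives $\int|K|\,dy\le C$. This proves the sup norm bounds and, by approximation, the formula for $C^1$ forms.

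For $P$, the kernel depends on $x$ only through $\zeta'$ and the first derivatives $\varrho_j(\zeta')$. The $C^2$ bounds therefore give $|\nabla_xK|\le C|\Psi|^{-1/2-n}$. Under the hypothesis of (b), the same bound holds for $\nabla_yK$, for both operators.

Use a smooth cutoff in $|\Psi|/\tau$ to write $K=K'+K''$, with $K'$ supported in $|\Psi|\le2\tau$ and $K''$ in $|\Psi|\ge\tau$. Dyadic summation using (4.1) gives, for the gradients just described,
$$\int|K'|\,dy\le C\tau^{1/2},\qquad\int|K''|\,dy\le C,\qquad\int|\nabla K''|\,dy\le C\tau^{-1/2}.$$
Taking $\tau=|x-x'|$ gives $|Pf(x)-Pf(x')|\le C|x-x'|^{1/2}\|f\|_0$.

For (b), take $\tau=1/R$. The Fourier support condition allows us to write $g=\sum\partial_jg_j$ with $\|g_j\|_0\le CR^{-1}\|g\|_0$. Estimate the $K'$ term directly and integrate by parts in the $K''$ term. ∎

## 5. Smoothing a closed form within its cohomology class

We first construct a parametrix for the abstract operator $\bar\partial_X$. We assume throughout that $\delta$ is small enough for the next lemma.

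**Lemma 3.** *If $\delta$ is small, then for each $p\in B_3$ there is a smooth $Z_p\in\mathcal Z$ with $\|Z_p-Z_*\|_{C^3}\le\kappa$ and the following property. If $Y^p$ is its frame, every coefficient $c$ of $X_\alpha-Y^p_\alpha$ satisfies*
$$|c(x)|\le C|x-p|^{3/2},\qquad|\nabla c(x)|\le C|x-p|^{1/2}\qquad(x\in B_3).\tag{5.1}$$

*Proof.* Let $m_\alpha$ be the first-order Taylor polynomial of $X_\alpha Z_*$ at $p$. Put $c_{\alpha\beta}=X_\alpha X_\beta Z_*(p)=c_{\beta\alpha}$ and $\nu_\alpha=\bar z_\alpha-\bar z_\alpha(p)$. The polynomial
$$\pi=-\sum\nu_\beta m_\beta+\tfrac12\sum c_{\beta\gamma}\nu_\beta\nu_\gamma$$
satisfies
$$X_\alpha\pi=-m_\alpha-\sum_\beta\nu_\beta(X_\alpha m_\beta-c_{\alpha\beta})=-m_\alpha+O(|x-p|^2).$$
By (3.1), its coefficients tend to zero with $\delta$, uniformly in $p$. Let $Z_p=Z_*+\chi\pi$, where $\chi\in C_c^\infty(B_4)$ is fixed and equals $1$ on $B_3$. Then $X_\alpha Z_p$ is bounded in $C^{3/2}$ and vanishes at $p$ together with its gradient. Now apply (3.2). ∎

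**Proposition 4.** *There is a linear operator $H$ from forms $\eta\in C_c^1(B_2)$ to functions on $\mathbb R^d$, independent of $a$ and $b$, such that for $0\le a\le b$,*
$$\|H\eta\|_{a+1/2}\le C\|\eta\|_a,\tag{5.2}$$
$$\|\eta-\bar\partial_XH\eta\|_{\min(a+1/10,\,b)}\le C\big(\|\eta\|_a+\|\bar\partial_X\eta\|_a\big).\tag{5.3}$$

*Proof.* **Construction.** For $k\ge4$ put $R=2^k$, $\ell=R^{-2/5}$ and $\eta_k=\Delta_k\eta$. Note that
$$R^{-1/2}\ell^{-1}=R^{1/2}\ell^{3/2}=R^{-1/10}.\tag{5.4}$$
Choose balls $B(p_i,\ell)\subset B_3$ with bounded overlap, and smooth functions $\varphi_i,\psi_i$ supported in them with derivatives of order $m$ bounded by $C_m\ell^{-m}$. We require $\sum\varphi_i=1$ on $B_{5/2}$ and $\psi_i=1$ on $\operatorname{supp}\varphi_i$.

Let $Y^i,P_i,Q_i$ belong to $Z_{p_i}$. Define
$$v_i=P_i(\varphi_i\eta_k),\qquad u_k=\sum_i\psi_iv_i,\qquad U_k=S_{k+1}u_k,\qquad H\eta=\sum_{k\ge4}U_k.$$
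Lemma 2(b) gives
$$\sup_{B_3}|v_i|+\|u_k\|_0+\|U_k\|_0\le CR^{-1/2}\|\eta_k\|_0.\tag{5.5}$$
With (2.1), this proves (5.2).

**The error at one frequency.** Normalize so that $\|\eta\|_a+\|\bar\partial_X\eta\|_a\le1$. By Lemma 1,
$$\|\eta_k\|_0+\|\bar\partial_X\eta_k\|_0\le CR^{-a}.$$
Let $X^{(k)}$ be obtained by applying $S_{k-4}$ to the coefficients of $X$. The coefficients of $X-X^{(k)}$ are $O(R^{-3/2})$. Write
$$\bar\partial_{Y^i}(\varphi_i\eta_k)=\bar\partial_{Y^i}\varphi_i\wedge\eta_k+\varphi_i(\bar\partial_{Y^i}-\bar\partial_X)\eta_k+\varphi_i(\bar\partial_X-\bar\partial_{X^{(k)}})\eta_k+\varphi_i\bar\partial_{X^{(k)}}\eta_k,$$
and apply $Q_i$ to the four terms.

- The first contributes $O(R^{-1/2}\ell^{-1}R^{-a})$, by Lemma 2(b).
- The second contributes $O(R^{-1/2}\ell^{3/2}R^{1-a})$, by (5.1) and Lemma 2(b) applied to the first derivatives of $\eta_k$.
- The third is $O(R^{-1/2-a})$, and so is its contribution, by Lemma 2(a).
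- In the fourth, $\bar\partial_{X^{(k)}}\eta_k$ is $O(R^{-a})$ and has Fourier support in $\{R/4\le|\xi|\le4R\}$. It contributes $O(R^{-1/2-a})$, by Lemma 2(b).

By (5.4), $Q_i\bar\partial_{Y^i}(\varphi_i\eta_k)=O(R^{-a-1/10})$.

The homotopy formula gives, in distributions,
$$\eta_k-\bar\partial_Xu_k=\Big(1-\sum_i\varphi_i\Big)\eta_k+\sum_i\Big[\psi_iQ_i\bar\partial_{Y^i}(\varphi_i\eta_k)-v_i\bar\partial_X\psi_i\Big]-\sum_i\psi_i(\bar\partial_X-\bar\partial_{Y^i})v_i.$$
The first term is $O(R^{-m})$ for every $m$, since it vanishes on $B_{5/2}$ and $\eta$ is supported in $B_2$. The middle sum is $O(R^{-a-1/10})$, by the preceding estimate, (5.4) and (5.5).

By (5.1) and (5.5), the last sum has the form $G_0+\sum_j\partial_jG_j$ with
$$\|G_0\|_0\le C\ell^{1/2}R^{-a-1/2},\qquad\|G_j\|_0\le C\ell^{3/2}R^{-a-1/2}.$$
After we apply $S_{k+1}$, it too is $O(R^{-a-1/10})$.

Finally, $S_{k+1}\eta_k=\eta_k$, and $[X_\alpha,S_{k+1}]u_k=O(R^{-a-1/2})$ by (2.2). Therefore $\eta_k-\bar\partial_XU_k=O(R^{-a-1/10})$. Since $\|\nabla U_k\|_0\le CR^{1/2-a}$, we also have
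$$\|\eta_k-\bar\partial_{X^{(k)}}U_k\|_0\le CR^{-a-1/10}.\tag{5.6}$$

**Summation.** We have
$$\eta-\bar\partial_XH\eta=S_3\eta+\sum_{k\ge4}\big(\eta_k-\bar\partial_{X^{(k)}}U_k\big)-\sum_{l\ge1}\bar\partial_{\Delta_lX}\Big(\sum_{4\le k\le l+3}U_k\Big).$$
The term $S_3\eta$ is bounded in every $\Lambda^c$. The first sum is bounded in $\Lambda^{a+1/10}$ by (5.6) and (2.1).

The $l$-th term of the last sum has Fourier support in $\{|\xi|\le C2^l\}$. Its sup norm is at most $C2^{-lb}\sum_{k\le l+3}2^{k(1/2-a)}$. This is $O(2^{-lb})$ if $a\ge1$. If $a<1$ it is $O(2^{-l(b-1+a)})$, hence $O(2^{-l(a+1/2)})$. Now (2.1) gives (5.3). ∎

Localizing and iterating $H$ gives the smoothing we need.

**Lemma 5.** *Let $D\subset B_1$ be open, let $0<r\le1$, and let $\omega\in\Lambda^b(D)$ satisfy $\bar\partial_X\omega=0$ on $D$. There is $u\in\Lambda^{b+1/2}$, compactly supported in $D$, such that*
$$\|u\|_{a+1/2}\le Cr^{-N}\|\omega\|_{a,D}\qquad(0\le a\le b),$$
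$$\|\omega-\bar\partial_Xu\|_{b,G}\le Cr^{-N}\sup_{G^r}|\omega|\qquad\text{for every open }G\text{ with }G^r\subset D.$$
*The constants are independent of $D$ and $G$. If $s=\infty$ and $\omega$ is smooth, then $u$ is smooth.*

*Proof.* Let $J=\lceil10b\rceil$ and $r'=r/J$. Take a smooth partition of unity $\varphi_i$ on $B_1$ with $O(r^{-d})$ members. Take cutoffs $\psi_i$ equal to $1$ on $\operatorname{supp}\varphi_i$, with supports of diameter less than $r'$. Choose all these functions with derivatives of order $m$ bounded by $C_mr^{-m}$. Keep only the indices with $\operatorname{supp}\psi_i\subset D$, and put
$$\mathcal A\omega=\sum\psi_iH(\varphi_i\omega),\qquad\mathcal B\omega=\omega-\bar\partial_X\mathcal A\omega.$$
Since $\mathcal A\omega\in C^2$, the form $\mathcal B\omega$ is closed. We have $\bar\partial_X(\varphi_i\omega)=\bar\partial_X\varphi_i\wedge\omega$ and
$$\mathcal B\omega=\Big(1-\sum\varphi_i\Big)\omega+\sum\psi_i\big(\varphi_i\omega-\bar\partial_XH(\varphi_i\omega)\big)-\sum H(\varphi_i\omega)\,\bar\partial_X\psi_i.\tag{5.7}$$
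Proposition 4 therefore gives
$$\|\mathcal A\omega\|_{a+1/2}+\|\mathcal B\omega\|_{a,D}\le Cr^{-N}\|\omega\|_{a,D}.$$

Suppose $G^{r'}\subset D$. Every cutoff whose support meets $G$ is supported in $G^{r'}$, and so was kept. Hence the first term of (5.7) vanishes on $G$, and
$$\|\mathcal B\omega\|_{\min(a+1/10,\,b),\,G}\le Cr^{-N}\|\omega\|_{a,G^{r'}}.$$
Take $u=\sum_{m=0}^{J-1}\mathcal A\mathcal B^m\omega$, so that $\omega-\bar\partial_Xu=\mathcal B^J\omega$, and iterate these two estimates. Smoothness follows from (5.2). ∎

## 6. The weighted correction

In this section $Z\in\mathcal Z$, $h=\operatorname{Re}Z^n$, and the parameters satisfy
$$\rho_*\le\rho\le2\rho_*,\qquad0\le\lambda\le\mu,\qquad\mu\ge2,\qquad\Gamma=e^{\mu-\lambda},\qquad0<\varepsilon\le\Gamma^{-2}.\tag{6.1}$$
Put
$$D=\{h<\rho\},\qquad D_m=\{h<\rho-m/\mu\},\qquad W=e^{\mu(h-\rho)},\qquad r=\frac1{C_0\mu}.$$
By (3.3), $h$ changes by at most $1/\mu$ within distance $r$ of any point of $D$. So $W$ changes there by a factor of at most $e$. Since $\rho-h\le3\rho_*\le1$, we also have
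$$e^{\lambda(h-\rho)}\le\min(1,\Gamma W)\quad\text{on }D.\tag{6.2}$$

The next lemma is the core of the proof. It raises the exponent from $\lambda$ to $\mu$, and **no factor $\Gamma$ appears in the new error** (6.5).

**Lemma 6.** *Suppose that $|\bar\partial_XZ|\le\varepsilon$ on $D$. Let $\eta$ be a $C^1$ form on $D$ with*
$$|\eta|+|\nabla\eta|\le C\varepsilon e^{\lambda(h-\rho)},\qquad|\bar\partial_X\eta|\le C\varepsilon^2e^{\lambda(h-\rho)}.\tag{6.3}$$
*Then there is $F\in C_c^\infty(B_1)$ such that*
$$\|F\|_{C^m}\le C_m(\mu\Gamma^2)^m\,\Gamma\varepsilon\qquad(m=0,1,2,\dots),\tag{6.4}$$
*and, on $D_3$,*
$$|\eta+\bar\partial_XF|\le C\mu\varepsilon W,\tag{6.5}$$
$$|F|+|\nabla F|\le C\mu\Gamma^2\varepsilon W.\tag{6.6}$$

*Proof.* By mollifying $Z-Z_*$, choose a smooth $\tilde Z\in\mathcal Z$ with $|\tilde Z-Z|\le1/\mu$ and with $|\bar\partial_X\tilde Z|\le2\varepsilon$ on $D$. Let $Y,P,Q$ belong to $\tilde Z$. We use only part (a) of Lemma 2, so no higher norms of $\tilde Z$ enter. By (3.2), the coefficients of $X-Y$ are $O(\varepsilon)$ on $D$. The function
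$$E=e^{\mu(\tilde Z^n-\rho)}$$
satisfies $\bar\partial_YE=0$, $|E|\asymp W$, and $|\nabla E|\le C\mu W$ on $B_4$.

Let $\chi=\chi_0(\mu(h-\rho))$, where $\chi_0$ is a fixed smooth function equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put $f=\chi E^{-1}\eta$, a $C^1$ form with compact support in $D$. By (6.2) and (6.3), $\|f\|_0\le C\Gamma\varepsilon$. Next,
$$\bar\partial_Yf=E^{-1}\bar\partial_Y\chi\wedge\eta+\chi E^{-1}\big((\bar\partial_Y-\bar\partial_X)\eta+\bar\partial_X\eta\big).$$
On the support of $d\chi$ we have $|E|\asymp1$ and $|\eta|\le C\varepsilon$. So the first term is $O(\mu\varepsilon)$. The second is $O(\Gamma\varepsilon^2)$ by (6.2) and (6.3). Hence
$$\|\bar\partial_Yf\|_0\le C\mu\varepsilon.$$

Set $F_0=-\chi E\,Pf$. It is supported in $D$, and $|F_0|\le C\Gamma\varepsilon W$. By Lemma 2(a), on $D_2$,
$$\eta+\bar\partial_YF_0=g,\qquad\text{where } g=E\,Q\bar\partial_Yf,\quad|g|\le C\mu\varepsilon W.\tag{6.7}$$

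Let $\tau=r\Gamma^{-2}$ and $F=\phi_\tau*F_0$, where $\phi\in C_c^\infty(B_1)$ has integral $1$. Since $W\le1$ on $D$, (6.4) follows.

If $x\in D_3$ and $|y-x|\le\tau$, then $y\in D_2$. The Hölder estimate for $P$ gives
$$|F_0(y)-F_0(x)|\le C\Gamma\varepsilon\,(\mu\tau+\tau^{1/2})\,W(x)\le C\varepsilon W(x).\tag{6.8}$$
Thus $|\nabla F|\le C\tau^{-1}\varepsilon W$ on $D_3$. Together with the bound for $F_0$, this proves (6.6).

By (6.7), on $D_3$,
$$\eta+\bar\partial_XF=(\eta-\phi_\tau*\eta)+\phi_\tau*g+[\bar\partial_Y,\phi_\tau*]F_0+(\bar\partial_X-\bar\partial_Y)F.$$
The four terms are bounded, respectively, by constant multiples of
$$\tau\Gamma\varepsilon W,\qquad\mu\varepsilon W,\qquad\varepsilon W,\qquad\mu\Gamma^2\varepsilon^2W.$$
For the third we used (2.2) and (6.8). Since $\tau\Gamma\le1$ and $\Gamma^2\varepsilon\le1$, this proves (6.5). ∎

We say that $Z\in\mathcal Z$ satisfies $\mathsf E(\rho,\lambda,\varepsilon,a)$ if $Z-Z_*\in\Lambda^{s+1/2}$ and $\omega=\bar\partial_XZ$ obeys
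$$|\omega|+|\nabla\omega|\le\varepsilon e^{\lambda(h-\rho)}\ \text{ on }D,\qquad\|\omega\|_{a,D}\le\varepsilon.\tag{6.9}$$

**Proposition 7.** *Let $s_0\le a\le b$, so that $a=b=s$ when $s$ is finite. There is $N$ with the following property. If (6.1) and $\mathsf E(\rho,\lambda,\varepsilon,a)$ hold, then there is a map $Z^+$, with $Z^+-Z\in\Lambda^{s+1/2}$ supported in $B_1$, such that*
$$\|Z^+-Z\|_{a+1/2}+\|Z^+-Z\|_{C^2}\le(\mu\Gamma)^N\varepsilon.\tag{6.10}$$
*Moreover, $\omega^+=\bar\partial_XZ^+$ satisfies, for every open $G\subset D_4$,*
$$|\omega^+|+|\nabla\omega^+|\le\mu^N\varepsilon W\ \text{ on }D_4,\qquad\|\omega^+\|_{b,G}\le\mu^N\varepsilon\sup_GW.\tag{6.11}$$

*Proof.* Since $\mu\ge2$, constants can be absorbed into powers of $\mu$. Apply Lemma 6 to the closed form $\eta=\omega$, and put $\omega'=\bar\partial_X(Z+F)$. This form is closed and belongs to $\Lambda^b(D)$. By (6.4), (6.5) and (6.9),
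$$\|\omega'\|_{a,D}\le(\mu\Gamma)^N\varepsilon,\qquad|\omega'|\le C\mu\varepsilon W\ \text{ on }D_3.\tag{6.12}$$
Apply Lemma 5 to $\omega'$ with $r=1/(C_0\mu)$, and set $Z^+=Z+F-u$. The first estimate of that lemma and (6.4) give (6.10), since $a+1/2>2$.

If $G\subset D_4$, then $G^r\subset D_3$, so
$$\|\omega^+\|_{b,G}\le Cr^{-N}\sup_{G^r}|\omega'|\le C\mu^{N+1}\varepsilon\sup_GW.$$
The pointwise bound follows by taking for $G$ arbitrarily small balls, since $\Lambda^b(\mathbb R^d)\subset C^1(\mathbb R^d)$. ∎

## 7. Proof of Theorem A

Put
$$\lambda_j=j^2,\qquad\rho_j=\rho_*(1+j^{-1/2}),\qquad\varepsilon_j=\exp(-j^{5/4}),\qquad\Gamma_j=e^{\lambda_{j+1}-\lambda_j}=e^{2j+1}.$$
Then
$$\lambda_{j+1}(\rho_j-\rho_{j+1})\ge\tfrac12\rho_*\sqrt j,\qquad\log(\varepsilon_j/\varepsilon_{j+1})\le\tfrac54(j+1)^{1/4}.$$
Consequently, for every $N$ there is $J(N)\geq1$ such that, for all $j\ge J(N)$,
$$\varepsilon_j\le\Gamma_j^{-2},\qquad(\lambda_{j+1}\Gamma_j)^N\varepsilon_j\le\frac{2^{-j}\kappa}{\lambda_{j+1}},\tag{7.1}$$
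$$\lambda_{j+1}(\rho_j-\rho_{j+1})\ge5,\qquad\lambda_{j+1}^N\,e^{1-\lambda_{j+1}(\rho_j-\rho_{j+1})}\,\varepsilon_j\le\varepsilon_{j+1}.\tag{7.2}$$

**The inductive step.** Let $N$ be given by Proposition 7 for the pair $(a,b)$, and let $j\ge J(N)$. Suppose that $Z_j$ satisfies $\mathsf E(\rho_j,\lambda_j,\varepsilon_j,a)$ and
$$\|Z_j-Z_*\|_{C^2}\le(1-2^{1-j})\kappa.\tag{7.3}$$
Apply the proposition with $\mu=\lambda_{j+1}$, and put $Z_{j+1}=Z_j^+$. By (6.10) and (7.1),
$$\|Z_{j+1}-Z_j\|_{a+1/2}+\|Z_{j+1}-Z_j\|_{C^2}\le2^{-j}\kappa/\mu.\tag{7.4}$$
So (7.3) holds for $j+1$, we have $Z_{j+1}\in\mathcal Z$, and the heights satisfy $|h_{j+1}-h_j|\le1/\mu$.

By the first inequality in (7.2), the new cap $G=\{h_{j+1}<\rho_{j+1}\}$ lies in $\{h_j<\rho_j-4/\mu\}$. By the second,
$$\mu^N\varepsilon_j\,e^{\mu(h_j-\rho_j)}\le\varepsilon_{j+1}\,e^{\lambda_{j+1}(h_{j+1}-\rho_{j+1})}.$$
The right side is at most $\varepsilon_{j+1}$ on $G$. Hence (6.11) shows that $Z_{j+1}$ satisfies $\mathsf E(\rho_{j+1},\lambda_{j+1},\varepsilon_{j+1},b)$.

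**The start.** Let $N$ correspond to $a=b=s_0$, and put $j_*=J(N)$. This index is independent of $\delta$. By (3.1), we can now fix $\delta$ so small that $Z_{j_*}:=Z_*$ satisfies $\mathsf E(\rho_{j_*},\lambda_{j_*},\varepsilon_{j_*},s_0)$.

**Finite $s$.** Iterate with $a=b=s$. By (7.4), $Z_j-Z_*$ converges in $\Lambda^{s+1/2}$. The limit map $Z_\infty$ lies in $\mathcal Z$, so it is an embedding. Every cap contains $U$, and there $|\bar\partial_XZ_j|\le\varepsilon_j\to0$. Thus $\bar\partial_XZ_\infty=0$ on $U$.

**The case $s=\infty$.** With $\delta$ fixed, choose indices $j_*=j_2<j_3<j_4<\cdots$ as follows. For each integer $b\ge3$, take $j_b$ beyond the thresholds $J(N)$ of the pairs $(b-1,b)$ and $(b,b)$.

For $j_b\le j<j_{b+1}$, perform the step with the pair $(b,b)$, except that at $j=j_b$, $b\ge3$, we use $(b-1,b)$. Every $Z_j$ is smooth, and (7.4) gives convergence in every $\Lambda^a$. As before, the limit is an embedding and is CR on $U$.

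Undoing the dilation proves Theorem A. ∎

## 8. Proof of Theorem B

In the frame $X_\alpha$, the hypothesis says that the operators $X_\alpha+\Theta_\alpha$ commute. Write $\mathcal D=\bar\partial_X+\Theta$. Dilation replaces $\Theta_\alpha$ by $\delta\Theta_\alpha(\delta z,\delta^2t)$. After the same cutoff as before, $\|\Theta\|_{s_0}\to0$ as $\delta\to0$. Constants may now also depend on the rank and on a bound for $\|\Theta\|_b$.

Lemma 5 holds with $\mathcal D$ in place of $\bar\partial_X$. To see this, keep $\mathcal A$ and put $\mathcal B=I-\mathcal D\mathcal A$. If $\mathcal D\omega=0$, then $\bar\partial_X(\varphi_i\omega)=(\bar\partial_X\varphi_i-\varphi_i\Theta)\wedge\omega$, which obeys the same bounds as before. Formula (5.7) acquires the extra term $-\Theta\mathcal A\omega$, which is estimated like its last term.

We run the iteration for pairs $(Z,A)$, starting from $(Z_*,I)$. We require that $A-I\in\Lambda^{s+1/2}$, that $\|A-I\|_{C^2}$ obey the bound in (7.3), and that $\Omega=\mathcal DA$ satisfy (6.9). We use the operator norm on matrices, so $A^{-1}$ is bounded in $C^2$. It suffices to prove the analogue of Proposition 7 for $A$.

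Put $\eta=A^{-1}\Omega$. The identity $\mathcal D\Omega=0$ gives
$$X_\alpha\eta_\beta-X_\beta\eta_\alpha=-[\eta_\alpha,\eta_\beta].$$
So $\eta$ satisfies (6.3). Let $F$ be the matrix given by Lemma 6.

Let $\tilde A$ be the mollification of $A$ at scale $\Gamma^{-2}$. Then $\|\tilde A-A\|_{C^1}\le C\Gamma^{-2}$ and $\|\tilde A\|_{C^m}\le C_m\Gamma^{2m}$. For $A'=A+\tilde AF$ we have
$$\mathcal DA'=A(\eta+\bar\partial_XF)+\Omega F+\mathcal D\big((\tilde A-A)F\big).$$
By (6.5), (6.6) and $\varepsilon\Gamma^2\le1$, each term is $O(\mu\varepsilon W)$ on $D_3$. Also $\mathcal DA'=\Omega+\mathcal D(\tilde AF)$, so (6.4) gives $\|\mathcal DA'\|_{a,D}\le(\mu\Gamma)^N\varepsilon$.

These are the estimates (6.12). Lemma 5 for $\mathcal D$ now yields $A^+$ satisfying the analogues of (6.10) and (6.11). The induction of Section 7 applies to the pairs. It gives an invertible limit $A_\infty$ of class $\Lambda^{s+1/2}$ with $\mathcal DA_\infty=0$ on $U$. ∎

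## 9. Proof of Theorem C

As in Nirenberg's example [N], we perturb the flat structure on a sequence of shrinking sets. Put
$$w=t+i|z|^2,\qquad L_\alpha=\partial_{\bar z_\alpha}-iz_\alpha\partial_t,\qquad T=\partial_{z_1}-i\bar z_1\partial_t,$$
so that $L_\alpha w=Tw=0$. Let $r_k=2^{-k}$, $\epsilon_k=r_k^{2s}/k$, and $\Pi_k(z,t)=(r_kz,\,r_k^2(4+t))$. The sets $\Pi_k(B_1)$ are disjoint and shrink to $0$.

Fix $\varphi\in C_c^\infty(B_1)$ with $L_1\varphi\not\equiv0$. Summing over large $k$, define
$$u=\sum_kr_k\epsilon_k\,\varphi\circ\Pi_k^{-1},\qquad g_\alpha=\frac{L_\alpha u}{1+Tu},\qquad X_\alpha=L_\alpha-g_\alpha T.$$
Since $s>3/2$, we have $u\in C^2$. By homogeneity of $L_\alpha$ and $T$,
$$g_\alpha\circ\Pi_k=\frac{\epsilon_kL_\alpha\varphi}{1+\epsilon_kT\varphi}\quad\text{on }B_1.$$
So the derivatives of order $m$ of the $k$-th piece of $g_\alpha$ are $O(k^{-1}4^{k(m-s)})$. Summing finite differences shows that $g_\alpha\in\Lambda^s$. If $s$ is an integer, the disjoint supports and the factor $1/k$ give $g_\alpha\in C^s$.

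The $X_\alpha$ annihilate the independent $C^2$ functions $z_1+u,z_2,\dots,z_{n-1},w$, and they agree with the $L_\alpha$ to first order at $0$. Hence they span a strictly pseudoconvex CR structure near $0$.

Let $f$ be a CR function of class $\Lambda^c$ near $0$, with $c>s+1/2$. Decreasing $c$, we may assume it is not an integer. For $f_k=f\circ\Pi_k$, the equation $L_1f=g_1Tf$ gives
$$L_1f_k=r_k\epsilon_k\big(Tf(0)\,L_1\varphi+o(1)\big)\quad\text{uniformly on }B_1.\tag{9.1}$$
Let $m=\lceil c\rceil$ and $\psi=\overline{\partial_t^mL_1\varphi}$. Then $\int L_1\varphi\;\partial_t^m\psi\ne0$.

By Taylor's theorem in $t$ alone, $f_k$ differs by $O(r_k^{2c})$ from a polynomial in $t$ of degree less than $m$, with coefficients continuous in $z$. Therefore
$$\int L_1f_k\;\partial_t^m\psi=-\int f_k\;\partial_t^mL_1\psi=O(r_k^{2c})=o(r_k\epsilon_k).$$
Comparison with (9.1) gives $\partial_{z_1}f(0)=Tf(0)=0$. Also $\partial_{\bar z_1}f(0)=X_1f(0)=0$. Thus no CR map of class $\Lambda^c$ is an immersion at $0$. ∎
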